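\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\title{A sharp density theorem and an optimal equitable regularity lemma for semi-algebraic hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the best exponent in the density theorem of Fox, Pach, and Suk. Every $k$-partite semi-algebraic hypergraph in $\RR^d$ of bounded complexity and edge density $\eps$ contains a complete $k$-partite subhypergraph that uses an $\Omega(\eps^{(d+1)/2})$-fraction of each vertex class. This is tight for all $k\ge2$ and $d\ge1$. For $k\ge3$, the best previous exponent was $d$. Our bound is also polynomial in $k$, and it gives the estimate $O(n^{k-2/(d+1)})$ for the semi-algebraic Zarankiewicz problem.

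We further prove that the semi-algebraic regularity lemma holds with an equitable partition into $O(\eps^{-d})$ parts. This is optimal, and improves the bound $O(\eps^{-d-1})$ of Tidor and Yu. Finally, we strengthen the same-type lemma, and show that the constant in Pach's selection theorem is $2^{-\Theta(d\log d)}$.
\end{abstract}

\section{Introduction}

By a theorem of Erd\H os \cite{erdos}, a dense $k$-partite $k$-uniform hypergraph with $n$ vertices per class contains a complete $k$-partite subhypergraph with parts of size $\Omega((\log n)^{1/(k-1)})$. Random hypergraphs show that no more can be expected. When the edges are defined by a few polynomial inequalities, however, the parts can be chosen to have linear size. This was proved for graphs by Alon et al.~\cite{alon} and for hypergraphs by Fox et al.~\cite{gromov}. Here we determine how the size of the parts depends on the density.

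\medskip
\noindent{\bf Semi-algebraic setting.} Let $k\ge2$, and let $P_1,\ldots,P_k\subset\RR^d$ be finite sets, regarded as separate vertex classes even if they share points. A $k$-partite hypergraph $H$ with edge set $E\subseteq P_1\times\cdots\times P_k$ is \emph{semi-algebraic with complexity $(t,D)$} if there are a Boolean function $\Phi$ and polynomials $f_1,\ldots,f_t$ on $(\RR^d)^k$, of degree at most $D$ in each of the $k$ groups of variables, such that
$$x\in E\quad\Longleftrightarrow\quad\Phi(f_1(x)\ge0,\ldots,f_t(x)\ge0)=1$$
for all $x\in P_1\times\cdots\times P_k$. Its \emph{density} is $|E|/\prod_i|P_i|$. A tuple of subsets $P_i'\subseteq P_i$ is \emph{complete} if $P_1'\times\cdots\times P_k'\subseteq E$. It is \emph{homogeneous} if this product is contained in $E$ or disjoint from $E$. Throughout, $C$ denotes an absolute constant, not necessarily the same at each occurrence.

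\medskip
\noindent{\bf Density theorem for semi-algebraic hypergraphs.} Improving on \cite{gromov,hubard}, Fox, Pach, and Suk \cite[Theorem 1.1]{FPS} showed that density $\eps$ forces a complete tuple with
$$|P_i'|\ge\eps^{m+1}\,t^{-m}\,2^{-20km\log(m+1)}|P_i|,\qquad m=\tbinom{d+D}{d}-1.$$
Rubin \cite{rubin1} and Tidor and Yu \cite{TY} lowered the exponent of $\eps$ to $d$, with one of the sets as large as $\Omega(\eps|P_i|)$. For $k=2$, the exponent $(d+1)/2$ follows from the Zarankiewicz bound in \cite{TY}. Our main result is that the same exponent holds for every $k$.

\begin{theorem}\label{density}
Every $k$-partite semi-algebraic hypergraph in $\RR^d$ with complexity $(t,D)$ and density at least $\eps>0$ has a complete tuple $(P_1',\ldots,P_k')$ with
$$|P_i'|\ge\frac{\eps^{(d+1)/2}}{(Cd^3k^3tD)^{2d}}\,|P_i|\qquad\text{for all }i.$$
For every $k\ge2$ and $d\ge1$, the exponent $(d+1)/2$ is best possible, already for complexity $(2,1)$.
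\end{theorem}

Solving this inequality for $\eps$ gives the following.

\begin{corollary}\label{zar}
If, in addition, $|P_i|=n$ for all $i$ and there is no complete tuple of $u$-element sets, then
$$|E|\le(Cd^3k^3tD)^4\,u^{2/(d+1)}\,n^{k-2/(d+1)}.$$
\end{corollary}

For fixed $u$, the previous bound was $O(n^{k-k/((k-1)d+1)})$. It is due to Tidor and Yu \cite{TY}, who removed a factor $n^{o(1)}$ from the results of Fox et al.~\cite{FPSSZ} and Do \cite{do}. Corollary \ref{zar} has a smaller exponent whenever $k\ge3$ and $d\ge2$. In the plane, it is tight for every $k$: take $n$ points and $n$ lines with $\Omega(n^{4/3})$ incidences, and add $k-2$ classes on which the relation does not depend.

Theorem \ref{density} does not settle the joint dependence on $\eps$ and $tD$. For $k=2$, the bound in \cite{TY} gives the fraction $\Omega_d(\eps^{(d+1)/2}(tD)^{-d})$. We do not know whether $(tD)^{-2d}$ can be replaced by $(tD)^{-d}$ when $k\ge3$, and we make no claim that our powers of $d$ and $k$ are optimal.

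\medskip
\noindent{\bf Regularity lemma for semi-algebraic hypergraphs.} A partition is \emph{equitable} if the sizes of its parts differ by at most one. Fox, Pach, and Suk \cite[Theorem 1.3]{FPS} found an equitable partition into $\eps^{-c}$ parts, $c=c(k,d,t,D)$, in which at most an $\eps$-fraction of the $k$-tuples of parts fail to be homogeneous. Rubin \cite{rubin2} obtained $\eps^{-d-1-o(1)}$ parts. Tidor and Yu \cite{TY} obtained $O_{d,k}((tD)^d\eps^{-d-1})$ parts, and $O_{d,k}((tD/\eps)^d)$ parts if $d=1$ or if the partition need not be equitable. They also proved a lower bound matching the latter estimate, with the sum of the degrees in place of $tD$. We show that equitability costs only a constant factor. As in \cite{rubin2,TY}, the partition does not depend on the edges.

\begin{theorem}\label{reg}
Let $P_1,\ldots,P_k\subset\RR^d$ be finite, and let $1\le K\le\min_i|P_i|$. There are equitable partitions of these sets into $K$ parts each, with equal sets partitioned identically, that have the following property. In every semi-algebraic hypergraph on $P_1,\ldots,P_k$ with complexity $(t,D)$, the fraction of the $K^k$ tuples of parts that are not homogeneous is at most
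$$Cd^2k^2tD\,K^{-1/d}.$$
\end{theorem}

Thus $(Cd^2k^2tD/\eps)^d$ parts suffice for error $\eps$. Taking $P_1=\cdots=P_k$ gives the version for symmetric relations on a single set, since at most a $k^2/K$-fraction of the tuples repeat a part. We also get a second density bound, which is better than Theorem \ref{density} when $tD$ is large.

\begin{corollary}\label{second}
Under the hypotheses of Theorem \ref{density}, there is a complete tuple with $|P_i'|\ge\big(\eps/(Cd^2k^2tD)\big)^d|P_i|$ for all $i$.
\end{corollary}

\noindent{\bf Geometric applications.} We improve the three geometric results of \cite{FPS}. A point set in $\RR^d$ is in \emph{general position} if any $d+1$ of its points are affinely independent.

\medskip
\noindent\emph{1. Same-type lemma.} Sets $P_1',\ldots,P_m'$ have \emph{same-type transversals} if, for all $i_1<\cdots<i_{d+1}$, the orientation is constant on $P_{i_1}'\times\cdots\times P_{i_{d+1}}'$. B\'ar\'any and Valtr \cite{BV98} showed that sets in general position have subsets of linear size with this property. The fraction was improved to $2^{-O(d^3m\log m)}$ in \cite{FPS}, and to $d^{-50d^3}m^{-d^2}$ by Bukh and Vasileuski \cite{BV}; see also \cite{rubin1,rubin2}. We improve the dependence on $d$.

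\begin{theorem}\label{same}
Let $m>d$, and let $P_1,\ldots,P_m\subset\RR^d$ be disjoint finite sets whose union is in general position. There are subsets $P_i'\subseteq P_i$ with same-type transversals and $|P_i'|\ge\big(Cd^5\binom{m-1}{d}\big)^{-d}|P_i|$.
\end{theorem}

\noindent\emph{2. Homogeneous selections from hyperplanes.} The constant in the hyperplane selection theorem of B\'ar\'any and Pach \cite{BP} may be taken to be the same-type constant for $m=d+2$ (see \cite[Section 1]{FPS}). By Theorem \ref{same}, it is at least $2^{-O(d\log(d+1))}$, compared with $2^{-O(d^4\log(d+1))}$ in \cite{FPS}.

\medskip
\noindent\emph{3. Tverberg-type result for simplices.} Pach \cite{pach} proved the next statement with some constant $c_d>0$ in place of the explicit fraction. Fox, Pach, and Suk obtained $c_d\ge2^{-O(d^2\log(d+1))}$, while Karasev et al.~\cite{KKPPT} showed that $c_d\le e^{-(1/2-o(1))d\ln d}$.

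\begin{theorem}\label{select}
Let $r=d+1$, and let $P_1,\ldots,P_r\subset\RR^d$ be disjoint $n$-element sets whose union is in general position. There are a point $q$ and subsets $P_i'\subseteq P_i$ with
$$|P_i'|\ge\frac{n}{2r\,(36r^3)^r}$$
such that $q$ lies in every simplex with one vertex in each $P_i'$.
\end{theorem}

Hence the best constant is $c_d=2^{-\Theta(d\log d)}$.

\medskip
\noindent{\bf Organization.} Section \ref{sec:density} develops a cell decomposition and uses it to prove Theorem \ref{density}. Theorems \ref{same} and \ref{select} are proved in Section \ref{sec:app}, and Theorem \ref{reg} and Corollary \ref{second} in Section \ref{sec:reg}.

\section{Proof of Theorem \ref{density}}\label{sec:density}

We begin with an outline, ignoring constants. Each class is divided into $A^d$ cells, with $A\approx\eps^{-1/2}$, so that only a $1/A$-fraction of the tuples of cells are crossed by the defining polynomials. Inside a typical crossed tuple, the relation is essentially one-dimensional in each coordinate. We use this to cut each cell of the tuple into about $A$ blocks, so that moving one vertex within its block changes the relation with total probability $O(A^{-2})$. This is smaller than $\eps$, so some product of blocks has density at least $1/2$. The blocks have relative size $A^{-d-1}\approx\eps^{(d+1)/2}$, and passing from density $1/2$ to a complete tuple costs a factor independent of $\eps$.

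We write $\mu$ for the uniform probability measure on a vertex class or on a product of classes, and put $\Delta=tD$. After adding a small positive constant to each $f_j$, we may assume that no $f_j$ vanishes on $\prod_iP_i$. Then $F=f_1\cdots f_t$ is a nonzero polynomial of degree at most $\Delta$ in each group of variables, and small motions of the vertices preserve all signs.

Call a finite set \emph{generic} if the coordinates of its points are algebraically independent. To \emph{blow up} $H$ is to replace every vertex by a cloud of $N$ nearby points so that each class becomes generic. This preserves the density. A complete tuple in the blow-up projects to a complete tuple in $H$ whose sets have at least the same measure. We always take $N$ as large as needed.

Our first lemma is proved by random slicing, as in Vitushkin's bounds on metric entropy (see \cite{YC}). It uses the Milnor--Thom bound \cite{milnor}: a subset of $\RR^d$ defined by equations of degree at most $A$ has at most $(2A)^d$ connected components.

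\begin{lemma}\label{cover}
Let $g$ be a random polynomial on $\RR^d$ of degree at most $A$, where $A\ge1$, such that $\Pr[g(x)=0]=0$ for each $x$. Put $\rho(x,y)=\Pr[g(x)g(y)<0]$. For $0<r\le1$, the space $\RR^d$ can be covered by at most $(48dA/r)^d$ closed connected sets of $\rho$-diameter at most $r$.
\end{lemma}

\begin{proof}
The function $\rho$ is a pseudometric, and it is continuous by dominated convergence. Let $U(x,R)$ be the connected component of $\{y:\rho(x,y)<R\}$ containing $x$. Put $s=r/(6(d+1))$, and let $g_1,g_2,\ldots$ be independent copies of $g$.

Let $X$ be a real algebraic set of dimension at most $j$, and let $x\in X$. Let $n_i$ be the number of connected components of $X\cap\{g_1=\cdots=g_i=0\}$ that are contained in $U(x,(j+1)s)$. We claim that
\begin{equation}\label{slice}
\sum_{i=0}^js^{-i}\,\EE n_i\ge1,
\end{equation}
and prove this by induction on $j$. If the component of $X$ through $x$ lies in $U(x,s)$, then $n_0\ge1$. This always happens when $j=0$. Otherwise, since components of $X$ are path-connected, there is a path in $X$ from $x$ to a point $y$ with $\rho(x,y)=s$, along which $\rho(x,\cdot)\le s$. With probability at least $s$, the polynomial $g_1$ vanishes at a point $x'$ of this path, and then $U(x',js)\subseteq U(x,(j+1)s)$. Almost surely, $g_1$ vanishes identically on no irreducible component of $X$, so $X\cap\{g_1=0\}$ has dimension at most $j-1$. Applying the induction hypothesis to this set and $x'$ gives $\sum_{i=1}^js^{-(i-1)}\EE n_i\ge s$, which proves (\ref{slice}).

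Put $R=(d+1)s$, and suppose that $U(x_1,R),\ldots,U(x_\ell,R)$ are pairwise disjoint. Summing (\ref{slice}) over these points, with $X=\RR^d$ and $j=d$, gives
$$\ell\le\sum_{i=0}^ds^{-i}(2A)^d\le2(2A/s)^d\le(48dA/r)^d.$$
Take a maximal such family. For each $a\le\ell$, form the closure of the union of all sets $U(x,R)$ that meet $U(x_a,R)$. These $\ell$ sets are connected, cover $\RR^d$, and have diameter at most $6R=r$.
\end{proof}

The metric to which we first apply this lemma comes from a theorem of Forster.

\begin{lemma}[\cite{forster}]\label{forster}
Let $Y\subset\RR^M$ be a finite set of at least $M$ vectors, any $M$ of which are linearly independent. There is an invertible matrix $T$ such that the average of $(Ty)(Ty)^{\top}/\|Ty\|^2$ over $y\in Y$ equals $I/M$.
\end{lemma}

For an integer $A\ge0$, let $M(A)=\binom{A+d}{d}$, and let $v:\RR^d\to\RR^{M(A)}$ list all monomials of degree at most $A$. Let $X$ be a generic set with $|X|\ge M(A)$. Any $M(A)$ of its points have linearly independent images under $v$. Hence there is an invertible $T$ such that $\phi=Tv/\|Tv\|$ satisfies
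\begin{equation}\label{iso}
\EE_{x\in X}\,\phi(x)\phi(x)^{\top}=I/M(A).
\end{equation}
For $x,y\in\RR^d$, let $\angle(x,y)$ be the angle between $\phi(x)$ and $\phi(y)$. If $\gamma$ is a standard Gaussian vector, then the polynomial $g_\phi=\langle\gamma,Tv\rangle$ has opposite signs at $x$ and $y$ with probability $\angle(x,y)/\pi$.

Put $\Lambda=151d\sqrt k$. If $A\ge1$, then Lemma \ref{cover} covers $\RR^d$ by at most $(\Lambda A)^d$ connected sets of angular diameter at most $k^{-1/2}$. Assign each point of $X$ to one of these sets containing it. The resulting nonempty subsets $S$ of $X$ are its \emph{cells of degree $A$}, and $U(S)\supseteq S$ denotes the corresponding connected set. If $A=0$, then $\phi$ is constant, and we take the single cell $S=X$ with $U(S)=\RR^d$.

A tuple of cells $(S_1,\ldots,S_k)$ is \emph{crossed} if $F$ has a zero in $\prod_iU(S_i)$. This product is connected, so a tuple that is not crossed is homogeneous. Products of connected cells were used in this way in \cite{BV,rubin2,TY}, where the crossed tuples are estimated by counting connected components. We count dimensions instead, which avoids a loss exponential in $k$.

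\begin{lemma}\label{cross}
For $1\le i\le k$, let $X_i$ be divided into cells of degree $A_i$. Let $F\ne0$ have degree at most $\Delta$ in each group of variables. Then the crossed tuples of cells have total measure at most $4d\Delta\sum_i1/(A_i+1)$ in $\prod_iX_i$.
\end{lemma}

\begin{proof}
Let $\phi_i$ be the map chosen for $X_i$. Put $\psi(x)=\phi_1(x_1)\otimes\cdots\otimes\phi_k(x_k)$ and $M=\prod_iM(A_i)$. Let $L$ be the span of $\{\psi(y):F(y)=0\}$, and let $\Pi$ be the orthogonal projection onto $L$. By (\ref{iso}), the average of $\psi\psi^{\top}$ over $\prod_iX_i$ is $I/M$. Hence $\EE\|\Pi\psi(x)\|^2=\dim L/M$.

Linear functionals on the tensor product correspond to polynomials of degree at most $A_i$ in the $i$th group, for each $i$. The multiples of $F$ among them annihilate $L$. Therefore, setting $M(a)=0$ for $a<0$, we have $\dim L\le M-\prod_iM(A_i-\Delta)$. The difference $M(a)-M(a-1)$ is nondecreasing in $a$, and equals $dM(a)/(a+d)$ for $a\ge0$. It follows that
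$$\frac{\dim L}{M}\le\sum_i\Big(1-\frac{M(A_i-\Delta)}{M(A_i)}\Big)\le\sum_i\frac{d\Delta}{A_i+1}.$$
If $x$ lies in a crossed tuple, then some zero $y$ of $F$ has $\angle(x_i,y_i)\le k^{-1/2}$ for all $i$. Thus
$$\|\Pi\psi(x)\|^2\ge\langle\psi(x),\psi(y)\rangle^2\ge(1-1/k)^k\ge1/4,$$
and Markov's inequality finishes the proof.
\end{proof}

\begin{lemma}\label{half}
If $d\ge2$ and $H$ has density at least $1/2$, then $H$ has a complete tuple with $\mu(P_i')\ge(Cd^2k^2\Delta)^{-d}$ for all $i$.
\end{lemma}

\begin{proof}
Blow up $H$, and divide each class into cells of degree $A=32dk\Delta$. The crossed tuples have total measure at most $1/8$. So do the tuples that use a cell of measure less than $1/(8k(\Lambda A)^d)$. Some edge lies in a tuple of neither kind, and that tuple is complete. Since $8k\le(3\sqrt k)^d$, its cells are large enough.
\end{proof}

\noindent\emph{Proof of Theorem \ref{density}.} For $d=1$, the lower bound is contained in Corollary \ref{second}, whose proof does not use the present theorem. Assume that $d\ge2$.

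\medskip
\noindent\emph{Step 1: Spreading out the edges.} We use a variational argument in the style of Koml\'os (see \cite{FPS}). Let $\alpha=(d-1)/(d+1)\ge1/3$, and choose nonempty $X_i\subseteq P_i$ maximizing $|E\cap\prod_iX_i|/\prod_i|X_i|^\alpha$. The density $\eps'$ of this subhypergraph satisfies $\eps'\prod_i\mu(X_i)^{2/(d+1)}\ge\eps$. Hence $\mu(X_i)(\eps')^{(d+1)/2}\ge\eps^{(d+1)/2}$ for every $i$, and it suffices to treat the subhypergraph. We may therefore assume that $H$ has density exactly $\eps$, and that
\begin{equation}\label{spread}
\mu\{x\in E:x_i\in Y\}\le\eps\,\mu(Y)^\alpha\qquad\text{for all $i$ and all }Y\subseteq P_i.
\end{equation}
Now blow up $H$. Inequality (\ref{spread}) remains true, as one sees by choosing a random point from each cloud and using the concavity of $z^\alpha$.

Set
$$m=\big\lceil4k\sqrt{d/\eps}\,\big\rceil,\qquad A=m\Delta,\qquad M=M(A),\qquad\sigma=(4k)^{-3},$$
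$$K_0=(\Lambda A)^d,\qquad K_1=(768dA)^d,\qquad K_2=\frac{5K_0K_1}{\sigma M},\qquad\delta=\frac{\eps m}{24kK_2}.$$
Since $m\le5k\sqrt{d/\eps}$ and $(A/d)^d\le M\le(2A)^d$, we have $K_2\le(Cd^3k^2m\Delta)^d$ and
\begin{equation}\label{delta}
\eps^{(d+1)/2}(Cd^4k^3\Delta)^{-d}\le\delta\le\sigma/K_0.
\end{equation}
We take the blow-up large enough that $\delta|P_i|\ge1$ for all $i$.

Divide each class into cells of degree $A$. By Lemma \ref{cross}, the crossed tuples have total measure at most $4dk/m$. Call a cell \emph{heavy} if its measure is at least $\sigma/K_0$. The other cells of a class have total measure at most $\sigma$. By (\ref{spread}), the edges lying in tuples of heavy cells have measure at least $\eps-k\eps\sigma^{1/3}=3\eps/4$.

\medskip
\noindent\emph{Step 2: A second cover.} Fix $i$, and fix a product $W$ of heavy cells, one from each class other than $P_i$. Let $w$ be uniform in $W$. Let $\zeta$ be uniform in $[-\xi,\xi]$, where $\xi>0$ is smaller than every value of every $|f_j|$ on $\prod_hP_h$. Consider the $t$ random polynomials $f_j(\cdot,w)+\zeta$ on $\RR^d$, and let $p(x,y)$ be the probability that at least one of them has opposite signs at $x$ and $y$. Then $p$ is a pseudometric, and
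\begin{equation}\label{dom}
\Pr_{w\in W}\big[1_E(x,w)\ne1_E(y,w)\big]\le p(x,y)\qquad\text{for }x,y\in P_i.
\end{equation}

Take $m$ independent samples of $(w,\zeta)$. Keep each of the resulting $mt$ polynomials independently with probability $1/2$, and let $g_W$ be the product of those kept. It has degree at most $A$, and it has opposite signs at $x$ and $y$ with probability $\frac12(1-(1-p(x,y))^m)$. Let $g$ be $g_W$ or $g_{\phi_i}$, with probability $1/2$ each. Its pseudometric is
$$\rho=\frac{\angle}{2\pi}+\frac{1-(1-p)^m}{4}.$$
Lemma \ref{cover}, with $r=1/16$, covers $\RR^d$ by at most $K_1$ closed sets $V$. Each has angular diameter at most $\pi/8$. On each we also have $(1-p)^m\ge3/4$, so its $p$-diameter is at most $1/m$.

For a cell $S$ of $P_i$, let $N_W(S)$ be the number of sets $V$ that meet $U(S)$. Fix $V$ and $z\in V$. If $U(S)$ meets $V$, then every $x\in S$ satisfies $\angle(x,z)\le\pi/8+k^{-1/2}<1.1$, and so $\langle\phi_i(x),\phi_i(z)\rangle^2>1/5$. By (\ref{iso}), all such cells together have measure at most $5/M$. At most $5K_0/(\sigma M)$ of them are heavy. Summing over $V$, we obtain
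\begin{equation}\label{overlay}
\sum_{S\text{ heavy}}N_W(S)\le K_2.
\end{equation}

\noindent\emph{Step 3: Blocks.} We order each heavy cell $S$ of $P_i$ along a path, in the spirit of the spanning paths of Chazelle and Welzl \cite{CW}. Since $U(S)$ is connected and the sets $V$ are closed, the sets $V$ that meet $U(S)$ have a connected intersection graph. Walking around a spanning tree of this graph gives a sequence $V_1,\ldots,V_\ell$ that covers $S$, in which consecutive sets intersect and $\ell\le2N_W(S)$. For each $x\in S$, choose $a(x)$ with $x\in V_{a(x)}$. Then
$$p(x,y)\le\frac{|a(x)-a(y)|+1}{m}\qquad\text{for }x,y\in S.$$
Sort $S$ by $a(x)$, and cut it into consecutive \emph{blocks} $B$ with $\delta\le\mu(B)\le3\delta$. This is possible because $\mu(S)\ge\delta$ by (\ref{delta}), and $\delta|P_i|\ge1$. The ranges of $a$ on the blocks have total length at most $\ell$, so
\begin{equation}\label{blocks}
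\sum_{B\subseteq S}\mu(B)\operatorname{diam}_p(B)\le\frac{\mu(S)+6\delta N_W(S)}{m}.
\end{equation}

\noindent\emph{Step 4: A dense box.} Carry out Steps 2 and 3 for all $i$ and $W$. In every tuple of heavy cells, each of the $k$ cells is now divided into blocks, in a way that depends on the other $k-1$ cells. The products of these blocks, which we call \emph{boxes}, partition the product of the cells.

Let $x$ be uniform in $\prod_iP_i$. If $x$ lies in a box, let $x'$ be uniform in that box; otherwise let $x'=x$. As in the Efron--Stein inequality \cite{ES}, pass from $x$ to $x'$ one coordinate at a time. Given the tuple of cells, the coordinates other than the $i$th are uniform in $W$ at the $i$th step, and independent of $(x_i,x_i')$. The value of $1_E$ can change only if the tuple is crossed. By (\ref{dom}), (\ref{blocks}), and (\ref{overlay}), it changes at the $i$th step with probability at most
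$$\sum_W\mu(W)\sum_{\substack{S\text{ heavy}\\(S,W)\text{ crossed}}}\frac{\mu(S)+6\delta N_W(S)}{m}\le\frac{4dk}{m^2}+\frac{6\delta K_2}{m}\le\frac{\eps}{2k}.$$
Writing $\beta_R$ for the density of $E$ in a box $R$, we conclude that
$$\sum_R2\beta_R(1-\beta_R)\mu(R)=\Pr[1_E(x)\ne1_E(x')]\le\eps/2.$$
If every $\beta_R$ were less than $1/2$, the left side would be at least $\sum_R\beta_R\mu(R)\ge3\eps/4$. Hence some box has density at least $1/2$. Applying Lemma \ref{half} to it gives a complete tuple whose sets have measure at least $\delta(Cd^2k^2\Delta)^{-d}$. By (\ref{delta}), this is the required bound.

\medskip
\noindent\emph{Sharpness.} We use a standard slab construction; compare \cite{AS}. It is enough to take $k=2$, since further classes may be added without affecting the relation. Let $P_1$ and $P_2$ be fine grids in $[0,1]^d$, and let $\eta=2(d+1)\eps\le1$. Join $(x,s)\in P_1$ to $(y,u)\in P_2$, where $x,y\in\RR^{d-1}$, if
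$$0\le(d+1)s-u-\langle x,y\rangle\le\eta.$$
The complexity is $(2,1)$, and the density tends to $2\eps$ as the grids become finer.

Let $X$ and $Y$ be the convex hulls of the two sets of a complete pair. The inequalities hold on all of $X\times Y$, since they are affine in each point. Thus $X$ and $Y$ meet each line in the last coordinate direction in a segment of length at most $\eta$. Their projections $\bar X,\bar Y\subset\RR^{d-1}$ satisfy $|\langle x-x',y-y'\rangle|\le2\eta$ for all $x,x'\in\bar X$ and $y,y'\in\bar Y$. The Blaschke--Santal\'o inequality, applied to the difference bodies, gives $\operatorname{vol}\bar X\cdot\operatorname{vol}\bar Y=O_d(\eta^{d-1})$. Hence one of $X,Y$ has volume $O_d(\eps^{(d+1)/2})$. The fraction of grid points in a convex subset of the cube tends to its volume, uniformly in the subset, so the proof is complete. \hfill$\square$

\section{Geometric applications}\label{sec:app}

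\subsection{Same-type lemma}

\emph{Proof of Theorem \ref{same}.} We follow the local lemma argument of Bukh and Vasileuski \cite{BV}, using the cells of Section \ref{sec:density} with $k=d+1$. The polynomial $F$ is the orientation determinant, so $\Delta=1$. Put $b=(d+1)\binom{m-1}{d}$ and $A=\lceil4e^2d(d+1)b\rceil$.

Blow up the sets, and divide each into cells of degree $A$. Discard the cells of measure less than $1/((d+2)(\Lambda A)^d)$. This removes at most a $1/(d+2)$-fraction of each set. Independently for each $i$, choose a remaining cell $S_i$ of $P_i$, with probability proportional to its size.

By Lemma \ref{cross}, any $d+1$ of the chosen cells form a crossed tuple with probability at most
$$\Big(1-\frac1{d+2}\Big)^{-(d+1)}\frac{4d(d+1)}{A}\le\frac1{eb}.$$
Each such event is mutually independent of all but at most $b-1$ of the others. By the Lov\'asz local lemma, there is a choice for which none occurs. These cells have same-type transversals, and their measure is at least $\big(Cd^5\binom{m-1}{d}\big)^{-d}$. \hfill$\square$

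\subsection{A Tverberg-type result}

This proof is independent of the preceding ones. We rescale the points by solving a transport problem, related to the one studied by Carlier and Nazaret \cite{CN}. We then bound a spectral radius in terms of principal minors, an idea from the work of Rump \cite{rump}.

\medskip
\noindent\emph{Proof of Theorem \ref{select}.} We may assume that $n\ge2$. Write $\hat p=(1,p)\in\RR^r$. Consider the linear program of maximizing $\frac1n\sum_p\lambda(p)$ subject to
$$\lambda(p_1)+\cdots+\lambda(p_r)\le-\ln|\det(\hat p_1,\ldots,\hat p_r)|\qquad\text{for all }(p_1,\ldots,p_r)\in\textstyle\prod_iP_i.$$
It is feasible, and averaging the constraints shows that it is bounded. Fix an optimal $\lambda$, and put $x(p)=e^{\lambda(p)}\hat p$. By duality and complementary slackness, there is a probability distribution $\pi$ on $\prod_iP_i$, with uniform marginals, supported on tuples with $|\det(x(p_1),\ldots,x(p_r))|=1$. Let $Q_i$ be the convex hull of $\{\pm x(p):p\in P_i\}$. By multilinearity,
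\begin{equation}\label{det}
|\det(x_1,\ldots,x_r)|\le1\qquad\text{whenever }x_i\in Q_i\text{ for all }i.
\end{equation}

Let $\eta=1/(12r^3)$. The usual volume argument, in the span of $Q_i$, covers $Q_i$ by at most $(3/\eta)^r=(36r^3)^r$ translates of $\eta Q_i$. Partition $P_i$ accordingly. The parts with fewer than $n/(2r(36r^3)^r)$ points contain at most $n/(2r)$ points of $P_i$ in total. Hence some tuple $(b_1,\ldots,b_r)$ in the support of $\pi$ avoids all these small parts. Let $P_i'$ be the part containing $b_i$.

Change coordinates so that $x(b_i)=e_i$. This preserves (\ref{det}), and
$$x(p)\in e_i+2\eta Q_i\qquad\text{for all }p\in P_i'.$$
Define a matrix $G$ by $G_{ij}=\max_{x\in Q_i}|x_j|$. Its entries are positive, by general position and $n\ge2$. By the Perron--Frobenius theorem, there are $\theta>0$ and positive vectors $v,w$ with $Gv=\theta v$ and $w^{\top}G=\theta w^{\top}$.

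We claim that $\theta<3r^3$. For each $i$, choose $j$ with $G_{ij}v_j\ge\theta v_i/r$, and choose $y_i\in Q_i$ whose $j$th coordinate is $G_{ij}$. If $\xi$ is uniform in $\prod_j[-v_j,v_j]$, then $|\langle y_i,\xi\rangle|<\theta v_i/(2r^2)$ with probability at most $1/(2r)$. Fix $\xi$ for which this happens for no $i$, and put $z_i=-\xi_i/\langle y_i,\xi\rangle$. Then $|z_i|\le2r^2/\theta$. The vectors $e_i+z_iy_i$ are all orthogonal to $\xi\ne0$, so their determinant is zero. Expanding it and using (\ref{det}), we get
$$1\le(1+2r^2/\theta)^r-1.$$
Thus $\theta\le2r^3/\ln2<3r^3$, as claimed.

Now let $p_i\in P_i'$ be arbitrary. The matrix with rows $x(p_i)$ has the form $I+R$, where $|R_{ij}|\le2\eta G_{ij}$. Since $2\eta\theta<1/2$, the series $c^{\top}=\sum_{s\ge0}w^{\top}(-R)^s$ converges, and
$$|c_j-w_j|\le\sum_{s\ge1}(2\eta\theta)^sw_j<w_j.$$
Hence $c$ is positive and $w=\sum_ic_ix(p_i)$. In the original coordinates, $w$ is therefore a positive multiple of some $\hat q$, and $q$ is a convex combination of $p_1,\ldots,p_r$. As $w$ does not depend on the choice of the $p_i$, neither does $q$. \hfill$\square$

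\section{Regularity lemma for semi-algebraic hypergraphs}\label{sec:reg}

For $d\ge2$, we cut cells into parts of the right size and repeat with the leftover points. The leftovers shrink fast enough for the errors to form a geometric series. For $d=1$, we count critical points instead.

\medskip
\noindent\emph{Proof of Theorem \ref{reg}.} Only finitely many subsets of $\prod_iP_i$ have the form $\{f\ge0\}$. For each, fix a defining polynomial whose largest degree in a group of variables is as small as possible. Add a small positive constant to it, so that it defines the same subset and has no zero on $\prod_iP_i$. Now move the points of $\bigcup_iP_i$ to generic position without changing the signs of these finitely many polynomials. Every hypergraph of complexity $(t,D)$ can be described by $t$ of them, each of degree at most $D$ in each group. As before, let $F$ be their product and $\Delta=tD$. The partitions constructed below do not depend on $F$.

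\medskip
\noindent\emph{The case $d\ge2$.} The parts of $P_i$ must have one of two prescribed sizes. Split $P_i$ arbitrarily into at most two sets, each of which is to be cut into parts of a single size.

Suppose that a set $X$ of $\kappa s$ points is to be cut into $\kappa$ parts of size $s$. Put
$$A=\big\lfloor(\kappa/2k)^{1/d}/\Lambda\big\rfloor,$$
so that $M(A)\le\kappa\le|X|$. Divide $X$ into cells of degree $A$, and remove from each cell as many parts of size $s$ as possible. If $A=0$, nothing remains. Otherwise, fewer than $s$ points remain in each of at most $\kappa/(2k)$ cells. The remainder thus has $\kappa's$ points, for an integer $\kappa'\le\kappa/(2k)$, and we treat it in the same way. Equal sets $P_i$ are treated identically.

Call the sets $X$ that occur in this process the \emph{layers} of $P_i$, and denote their parameters by $\kappa_X$ and $A_X$. Since $(2k)^{-(1-1/d)}\le1/2$, summing over the layers of $P_i$ gives
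$$\sum_X\kappa_X\le\frac{K}{1-1/(2k)},\qquad\sum_X\frac{\kappa_X}{A_X+1}\le\Lambda(2k)^{1/d}\sum_X\kappa_X^{1-1/d}\le4\Lambda\sqrt{2k}\,K^{1-1/d}.$$

Choose a layer $X_i$ of each $P_i$, and consider the tuples of parts that were removed from these layers. Each has measure $\prod_i1/\kappa_{X_i}$ in $\prod_iX_i$. If it is not homogeneous, then it lies in a crossed tuple of cells. By Lemma \ref{cross}, the number of these tuples that are not homogeneous is at most
$$4d\Delta\,\prod_i\kappa_{X_i}\sum_i\frac1{A_{X_i}+1}.$$
Sum this over all choices of layers, using $(1-1/(2k))^{k-1}\ge1/2$. The total is at most
$$4d\Delta\cdot k\cdot2K^{k-1}\cdot4\Lambda\sqrt{2k}\,K^{1-1/d}\le Cd^2k^2\Delta K^{k-1/d}.$$

\noindent\emph{The case $d=1$.} Divide each $P_i$ equitably into $K$ sets of consecutive points. Choose $K+1$ numbers outside $P_i$ that enclose and separate these sets, and let $g_i(x_i)$ be the monic polynomial with these roots. We show that the number $b$ of non-homogeneous tuples is at most $4zK^k$, where $z=k\Delta/K$. We may assume that $z\le1/4$.

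Let $G=F\prod_ig_i$. The roots of the $g_i$ determine $K^k$ bounded open boxes. Each contains a connected component of $\{G\ne0\}$, and a box whose tuple is not homogeneous contains at least two. By Sard's theorem, we can choose a regular value $c$ of the map $\nabla\ln|G|$. The function $\ln|G|-\langle c,x\rangle$ attains a maximum on each bounded component. This gives at least $K^k+b$ nonsingular solutions of the system
$$g_i\,\partial_iF+(g_i'-c_ig_i)F=0,\qquad1\le i\le k.$$
The $i$th equation has degree at most $K+1+\Delta$ in $x_i$, and at most $\Delta$ in each other variable. The multihomogeneous B\'ezout theorem \cite{MS} bounds the number of isolated solutions by the permanent of the matrix of these degrees. Therefore
$$K^k+b\le\sum_{s=0}^k\binom ks s!\,\Delta^s(K+1)^{k-s}\le\frac{(K+1)^k}{1-z}\le\frac{K^k}{(1-z)^2}\le(1+4z)K^k,$$
as required. \hfill$\square$

\medskip
\noindent\emph{Proof of Corollary \ref{second}.} Let $K=\lceil(2Cd^2k^2tD/\eps)^d\rceil$, with $C$ as in Theorem \ref{reg}. Blow up $H$ so that $K$ divides the size of every class, and apply that theorem. The non-homogeneous tuples have total measure at most $\eps/2$, so some edge lies in a homogeneous tuple. This tuple is complete, and each of its parts has measure $1/K$. \hfill$\square$

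\end{document}
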